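\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}
\newcommand{\M}{\mathcal M}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Non-Archimedean Hermitian-Einstein metrics]{Hermitian-Einstein metrics and Donaldson's heat flow over non-Archimedean fields}
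\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a vector bundle on a polarized manifold $(X,L)$ over a field of Laurent series of characteristic zero. We prove a non-Archimedean Donaldson-Uhlenbeck-Yau theorem. For a semipositive model metric on $L$, the bundle has a Hermitian-Einstein metric exactly when it is slope semistable. For any continuous semipositive metric, stability is equivalent to coercivity of the Donaldson functional and yields a weak solution. These objects govern degenerations of complex manifolds in every dimension. Along a degenerating projective family, Hermitian-Einstein connections converge to connections determined by the non-Archimedean solution, and Donaldson's heat flow, in logarithmic time, converges to a gradient flow on a product of buildings.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A slope stable bundle over a compact K\"ahler manifold carries a Hermitian-Einstein metric. Beyond the case of curves this is due to S.K. Donaldson \cite{Do} and to K. Uhlenbeck and S.T. Yau \cite{UY}, and Donaldson obtains the metric as the limit of a heat flow. Over a projective manifold both objects have algebraic approximations. X. Wang related balanced metrics to the stability of the Gieseker point \cite{Wa}, and J. Keller and R. Seyyedali recovered the heat flow as a limit of flows on spaces of Hermitian norms \cite{KS}. Their argument uses the expansion of the Bergman kernel, so it concerns a fixed manifold and a bounded time. It does not say what happens when the manifold degenerates, nor what should replace the theory over a field such as $\mathbb C((t))$.

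In this paper we answer these two questions together. Let $E$ be a bundle on a polarized manifold $(X,L)$ over $\Bbbk((t))$, with $\Bbbk$ algebraically closed of characteristic zero. The K\"ahler form is replaced by a semipositive metric $\phi$ on $L$.
\begin{itemize}
\item If $\phi$ is a model metric, $E$ has a piecewise linear Hermitian-Einstein metric if and only if it is slope semistable (Theorem \ref{thm1}).
\item If $\phi$ is only continuous, semistability is equivalent to a lower bound for the Donaldson functional and stability to its coercivity. Geometrically stable bundles have weak solutions (Theorem \ref{thm2}).
\item For a degenerating family of complex projective manifolds, the Hermitian-Einstein connections converge on each component of the central fibre that carries volume. The limit is computed from the reduction of the metric of Theorem \ref{thm1} (Theorem \ref{thm3}).
\item For any bundle on a normal crossing degeneration, the heat flow at time $\tau\log|t|^{-2}$ converges, up to a conformal factor, to the non-Archimedean gradient flow at time $\tau$ (Theorem \ref{thm4}).
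\end{itemize}

The scalar counterpart of the first two statements is the non-Archimedean Calabi-Yau theorem of S. Boucksom, C. Favre and M. Jonsson \cite{BFJ2}. Its solutions are in general not model metrics, which is the reason for allowing continuous $\phi$. When $\phi$ comes from a smooth model, Theorem \ref{thm1} is the theorem of S. Langton \cite{La}. The idea that semistable reductions play the role of canonical metrics belongs to the programme of F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit \cite{HKKP}. Over the trivially valued field $\mathbb C$, a non-Archimedean Donaldson functional was introduced by Y. Hashimoto and J. Keller \cite{HK}. Limits of flat connections on degenerating curves were studied by G. Daskalopoulos and R. Wentworth \cite{DW1}. On a fixed manifold, the comparison between analytic and algebraic limits is due to J. Li \cite{Li} and to D. Greb, B. Sibley, M. Toma and R. Wentworth \cite{GSTW}; see also \cite{Zh}, and \cite{Lam} for the long time behaviour of the flow. We do not know of an earlier general existence theorem for bad reduction in higher dimension, or for metrics that are not model metrics.

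The paper is arranged as follows. Sections \ref{s2} and \ref{s3} introduce the equation and its functional. In Section \ref{s4} we bound the functional from below, for one $\phi$ at a time, by the non-Archimedean version of the balanced picture. The constants depend on the model. Section \ref{s5} removes this dependence and is the main step: a minimizing movement makes the reductions nearly semistable, and Bogomolov's inequality then shows that the functional is Lipschitz in $\phi$ for the uniform norm at the resulting metric. Section \ref{s6} is analytic. Its main tool is an estimate saying that two almost Hermitian-Einstein metrics have close connections, however far apart the metrics are. The theorems are stated and proved in Section \ref{s7}.

We prove no regularity for the weak solutions of Theorem \ref{thm2}. Theorems \ref{thm3} and \ref{thm4} concern K\"ahler metrics induced from projective space, and do not cover collapsing Ricci-flat metrics.

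\section{A quick review of metrics on Berkovich spaces}\label{s2}

Let $R=\Bbbk[[t]]$ and $K=\Bbbk((t))$, with $|t|=e^{-1}$. Let $X$ be a smooth, geometrically connected projective $K$-variety of dimension $n$, $L$ an ample line bundle and $E$ a bundle of rank $r$. Stability refers to the slope $\mu(F)=c_1(F)L^{n-1}/\rk F$. We put
$$\lambda=\mu(E)/L^n,\qquad \Delta=2rc_2-(r-1)c_1^2=c_1^2-2r\ch_2 .$$

A \emph{model} is a regular Deligne-Mumford stack $\cX$, proper and flat over $R$, with projective coarse space and generic fibre $X$, whose special fibre $\sum b_DD$ has simple normal crossing support. It is \emph{schematic} if it is a scheme. By functorial resolution \cite{Te}, two models are dominated by a third, and a vertical ideal becomes principal on a higher model. Extracting $m$-th roots of all components gives a model $\cX_m\to\cX$. Intersection numbers are rational, and can be computed on a generically finite cover by a regular projective scheme.

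A component $D$ defines a point $x_D$ of the Berkovich space $X^{an}$. A vertical $\Q$-divisor $Z$ defines a piecewise linear (PL) function $f_Z$, with $f_Z(x_D)=\mathrm{ord}_DZ/b_D$. A polynomial $\theta$ of degree $n$ in Chern classes on a model defines the measure $\sum b_D(\theta\cdot D)\delta_{x_D}$, also written $\theta$. Thus $\int f_Z\,\theta=Z\cdot\theta$, and the total mass is the degree of $\theta$ on $X$.

\begin{Def}
A \emph{PL metric} $h$ on $E$ is a vector bundle $\cE$ on some model with $\cE|_X=E$, taken up to pull-back to higher models.
\end{Def}

At $x\in X^{an}$, it gives a lattice, hence a norm $h(x)$, on the fibre of $E$ over a completed algebraic closure of the residue field.

PL metrics $\phi$ on $L$ are the usual model metrics. We write them additively and put $\omega_\phi=c_1(\cL)$. We call $\phi$ \emph{semiample} if it comes from a semiample $\Q$-line bundle on a schematic model, and \emph{semipositive} if it is a uniform limit of semiample metrics. A PL metric is semipositive exactly when $\cL$ is nef, and every schematic model is dominated by one on which $L$ has an ample $\Q$-extension \cite{BFJ1}. The measures $\omega_{\phi_1}\cdots\omega_{\phi_n}$ extend by continuity to semipositive metrics, and put no mass on proper Zariski closed sets \cite{CT}.

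\begin{Rmk}\label{mass}
Let $S$ be a product of $n-2$ classes $\omega_{\phi_j}$ with $\phi_j$ semipositive and PL. Suppose that $\cE\otimes\cA$ or $\cE^*\otimes\cA$ is globally generated for a line bundle $\cA$. Then $c_1^2S$ and $c_2S$ are positive measures for this bundle. So the total variation of $\Delta(\cE)S$ is bounded in terms of $E$, $L$ and $\cA|_X$. Passing to a cover, we get for any fixed $\cE$ a bound independent of $S$.
\end{Rmk}

\begin{Def}
Let $\phi$ be semipositive and PL. A PL metric $h$ is \emph{Hermitian-Einstein} if, on all sufficiently high models, for every component $D$ and every subsheaf $F\subset\cE|_D$,
\begin{equation}\label{HE}
c_1(F)\cdot\omega_\phi^{n-1}\le\lambda\,\rk F\;(\omega_\phi^n\cdot D),\quad\text{with equality for }F=\cE|_D.
\end{equation}
\end{Def}

Stacks are needed already in rank one. Take a curve whose special fibre has two reduced components meeting at two points, and a line bundle of bidegree $(1,-1)$. The solution is its twist by half of the first component.

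\section{The Donaldson functional}\label{s3}

\subsection{Geodesics}
Fix a PL metric $h_0$, given by $\cE_0$ on a schematic model. Let $T=\omega_{\phi_1}\cdots\omega_{\phi_{n-1}}$, with $\phi_j$ semipositive PL metrics on $L$. Since $\cE=\cE_0$ on $X$, the localized Chern character \cite[\S18.1]{Fu} refines $\Delta(\cE)-\Delta(\cE_0)$ to a class on the special fibre. The \emph{Donaldson functional} is
$$\M_T(h)=\frac1{2r}\big(\Delta(\cE)-\Delta(\cE_0)\big)\cdot T.$$
It is unchanged when $\cE$ is twisted by a vertical divisor, and changing $h_0$ adds a constant. Its dependence on one factor of $T$ is given by
\begin{equation}\label{change}
\M_{\omega_{\phi'}S}(h)-\M_{\omega_\phi S}(h)=\frac1{2r}\int(\phi'-\phi)\big(\Delta(\cE)-\Delta(\cE_0)\big)S.
\end{equation}
By Remark \ref{mass}, $\M_T(h)$ extends by continuity to all semipositive $\phi_j$. We write $\M_\phi$ when $T=\omega_\phi^{n-1}$.

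The Dirichlet energy $Q_T(f_Z)=-Z^2\cdot T$ is nonnegative, being the sum over pairs of components of $b_Db_{D'}(f_Z(x_D)-f_Z(x_{D'}))^2\,D\cdot D'\cdot T$. For semipositive PL metrics $\phi,\phi'$ we have $Q_T(\phi-\phi')\le2L^n\sup|\phi-\phi'|$. Hence, for a PL function $u$,
\begin{equation}\label{CS}
\Big|\int u\,(\omega_\phi-\omega_{\phi'})T\Big|^2\le 2L^n\sup|\phi-\phi'|\;Q_T(u).
\end{equation}

\begin{lem}\label{geod}
Let $h,h'$ be PL metrics. On a suitable model there are vertical divisors $Z_1\ge\dots\ge Z_r$ and local frames $(e_a)$ of $\cE$ with $\cE'=\bigoplus\cO(Z_a)e_a$. For rational $s\in[0,1]$, the sheaves $\bigoplus\cO(sZ_a)e_a$ define a PL metric $h_s$. The vectors $e_1,\dots,e_p$ span a subbundle $F_p$ of $\cE|_{W_p}$, where $W_p=Z_p-Z_{p+1}$. With $f_a=f_{Z_a}$,
\begin{align*}
\M_T(h_s)=\M_T(h)&-s\sum_{p<r}\Big(c_1(F_p)-\frac prc_1(\cE)\Big)\cdot W_p\cdot T\\
&+\frac{s^2}{2r}\sum_{a<b}Q_T(f_a-f_b).
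\end{align*}
\end{lem}

\begin{proof}
Make principal the fractional ideals generated by the minors of the identity map $\cE\dashrightarrow\cE'$. This map then has a Smith normal form locally. For $b>a$, the $(b,a)$ entry of a change of adapted frame lies in $\cO(Z_b-Z_a)$. So $h_s$ and $F_p$ are well defined.

For the formula we may assume $s=1$ and $Z_r=0$. Pass from $\cE$ to $\cE'$ by allowing poles along $W_p$ on the first $p$ vectors, successively for $p=1,\dots,r-1$. The $p$-th quotient is $F'_p(W_p)$, where $F_p'$ is a rank $p$ bundle on $W_p$ with determinant $(\det F_p)(\sum_{q<p}qW_q)$. By Riemann-Roch for the divisor $W_p$, its $\ch_2$ is $(c_1(F_p')+\frac p2W_p)W_p$. Thus $\ch_2$ changes by $\sum c_1(F_p)W_p+\frac12\sum Z_a^2$, while $c_1$ changes by $\sum Z_a=\sum pW_p$. The formula follows.
\end{proof}

The PL function $d(h,h')=f_1-f_r$ is, at each point, a distance between homothety classes of norms. Put $u_h=d(h,h_0)$. Evaluating $\M_T$ at the midpoint of $h_0$ and $h$ gives
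\begin{equation}\label{dir}
Q_T(u_h)\le4r\M_T(h)-8r\inf\M_T .
\end{equation}

\subsection{Parabolic metrics}
Let $\cX$ be a schematic model on which the $\phi_j$ are defined, with special fibre $\sum b_iD_i$ and points $x_i$. Let $\cB_m$ be the set of reflexive extensions of $E$ to $\cX_m$, and $\cB=\bigcup\cB_m$. An element $N\in\cB$ is determined by its norms at the $x_i$, and every PL metric $h$ has the same norms there as a unique $N(h)\in\cB$. The sheaf $N$ is locally free outside a vertical set of codimension three. Blowing up above this set and dividing by torsion gives a PL metric, which we call \emph{parabolic} and denote again by $N$.

\begin{lem}\label{retract}
Let $\cE$ define a parabolic metric, and let $D$ be a component that dominates no $D_i$. Then $c_1(\cE|_D)\cdot T=0$, and $c_1(F)\cdot T\le0$ for all $F\subset\cE|_D$. Moreover $\M_T(h)\ge\M_T(N(h))$ for every PL metric $h$.
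\end{lem}

\begin{proof}
Let $Y$ be the image of $D$ in $\cX_m$. If $\dim Y\le n-2$, then $T\cdot D$ is numerically zero. If $\dim Y=n-1$, it is a nonnegative multiple of a general fibre of $D\to Y$, along which $\cE$ is trivial. This proves the first assertion. Now apply Lemma \ref{geod} to the path from $N(h)$ to $h$. The $W_p$ are supported on such components, so both correction terms are nonnegative.
\end{proof}

In particular $\M_T(N)$ does not depend on the blow-up. It can be computed on $\cX_m$, ignoring vertical sets of codimension three.

For $N\in\cB_m$, let $N_i$ be its restriction to $D_i'=D_i/m$. This is a torsion-free sheaf, the \emph{reduction} of $N$ at $x_i$. For $F\subset N_i$ saturated, put
$$\deg^0F=mb_i\Big(c_1(F)-\frac{\rk F}rc_1(N_i)\Big)\cdot T.$$
For rational $0<s\le1$, let $N^{F,s}$ be obtained by allowing poles along $sD_i'$ in the direction of $F$. It is at distance at most $s/mb_i$ from $N$ at $x_i$, and equals $N$ at the other $x_j$. Also $N^{F,1}\in\cB_m$. Lemma \ref{geod} gives
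\begin{equation}\label{var}
\M_T(N^{F,s})=\M_T(N)-\frac s{mb_i}\deg^0F+O(s^2/m^2),
\end{equation}
where the constant depends only on $\cX$, $T$ and $r$.

Every element of $\cB$ arises from some $\cE\in\cB_1$, complete flags in the $\cE|_{D_i}$, and rational weights $\alpha$ in the polytope
$$P=\{1\ge\alpha_{i1}\ge\dots\ge\alpha_{ir}\ge0\text{ for all }i\}.$$
Namely, it is $\bigoplus\cO(\alpha_{ia}D_i)e_a$ at the generic point of $D_i$, in a frame adapted to the flag. For fixed $\cE$ and flags, we call this family a \emph{cell}. Its vertices lie in $\cB_1$.

\begin{lem}\label{cell}
On each cell, $\M_T$ is a polynomial of degree at most two in $\alpha$. Its coefficients have a common denominator independent of the cell, and only finitely many quadratic parts occur. If $\M_T$ is bounded below, it attains its minimum on $\cB$.
\end{lem}

\begin{proof}
At the generic point of a component $Y$ of $D_i\cap D_j$, there is a frame adapted to both flags, up to a permutation $w_Y$. The computation of Lemma \ref{geod}, made for one $D_i$ after another, gives the usual formula for parabolic Chern characters (cf. \cite[\S3.1]{Mo}). The change of $c_1$ is $\sum\alpha_{ia}D_i$, and that of $\ch_2$ is
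$$\sum_{i,a}\Big(\alpha_{ia}c_1(\mathrm{Gr}^i_a)+\frac12\alpha_{ia}^2D_i^2\Big)+\sum_{i<j}\sum_{Y,a}\alpha_{ia}\alpha_{j,w_Y(a)}[Y].$$
This proves the first two assertions.

On a cell, take a real minimum point lying in a face of least dimension. The quadratic part is definite along that face, since otherwise we could move to a smaller face at no cost. So the point solves an invertible linear system, whose matrix belongs to a finite list and whose right side has bounded denominator. Therefore it is rational, and the minima over the various cells lie in a discrete subgroup of $\mathbb R$.
\end{proof}

\section{The Gieseker point and stability}\label{s4}

In this section $\phi_1,\dots,\phi_{n-1}$ and a further metric $\psi$ are semiample. They and $h_0$ are defined on a schematic model $\cX$.

Choose $a_1\ll\dots\ll a_{n-1}$ large, with $a_j\cL_j$ globally generated, and put $a=\prod a_j$. Form linear combinations of $R$-bases of the $H^0(\cX,a_j\cL_j)$ with independent indeterminates $y$ as coefficients. They cut out a regular relative curve $\cC$ over $R'=\Bbbk(y)[[t]]$, with generic fibre $C$. On every higher model, its pull-back meets properly all subvarieties defined over $R$. Hence $a\M_T(h)$ is the Donaldson functional of $h|_C$. By the theorem of Mehta and Ramanathan \cite{MR}, we can arrange that $E|_C$ is semistable, or geometrically stable, if $E$ is.

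\begin{prop}\label{base}
If $E$ is semistable, there are constants $\delta\ge0$ and $c$, depending on all the data, such that every PL metric satisfies
$$\M_T(h)\ge\delta\int u_h\,\omega_\psi T-c.$$
If $E$ is geometrically stable, one can take $\delta>0$.
\end{prop}

\begin{proof}
The measure $\omega_\psi T$ is carried by the $x_i$, so by Lemma \ref{retract} we may assume $h\in\cB$. By Lemma \ref{cell}, some vertex $\cE$ of its cell has $\M_T(\cE)\le\M_T(h)+c$, and $u$ changes at the $x_i$ by at most $2$. So we may assume that $h$ is given by $\cE\in\cB_1$. After a twist, $\det\cE$ belongs to a finite list. The restriction of $\cE$ to $\cC$ is locally free.

Fix an ample bundle $\cO(1)$ on $\cC$. Take $l$ so large that $\cE_0(l)$ is globally generated and has no $H^1$, and put $V=H^0(C,E(l))$. For large $l$ the Gieseker point
$$G:\Lambda^rV\to H^0(C,\det(E(l)))$$
is semistable, respectively stable, for $SL(V)$ \cite{Gi,Wa}. The lattice $\Lambda=H^0(\cC,\cE(l))\subset V$ plays the role of the $L^2$ inner product. Write $\Lambda=\bigoplus R't^{-w_j}v_j$, where $(v_j)$ is a basis of $\Lambda_0=H^0(\cC,\cE_0(l))$, and let $\bar w$ be the mean of the $w_j$. Riemann-Roch for vertical sheaves on $\cC$ gives
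\begin{equation}\label{RR}
-a\M_T(h)+O(1)=\sum w_j-\mathrm{length}\,H^1(\cC,\cE(l))\le\bar w\dim V .
\end{equation}
Define $\gamma\in SL(V)$, over a finite extension, by $\gamma v_j=t^{\bar w-w_j}v_j$. Since $G$ maps the $r$-th exterior power of $\Lambda$ into a fixed lattice,
$$\log\|G\circ\Lambda^r\gamma\|\le c-r\bar w.$$

Some invariant polynomial does not vanish at $G$, so the left side is bounded below (cf. \cite{Bu}). Hence $\bar w\le c$, and \eqref{RR} bounds $\M_T$ below.

If $G$ is stable, its orbit map is finite. The entries of $\gamma^{\pm1}$ are then integral over the polynomial functions of $G\circ\Lambda^r\gamma$, so $\max|w_j-\bar w|\le c(c-\bar w)$. By \eqref{RR}, $w=\max(-w_j)$ is at most $c(\M_T(h)+c)$. Now $t^w\Lambda_0\subset\Lambda$, so $t^w\cE_0\subset\cE$ on $\cC$. As the determinant is bounded, $u_h(x_i)\le rw+c$ whenever $D_i$ meets $\cC$. These points carry $\omega_\psi T$.
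\end{proof}

\begin{prop}\label{converse}
Let $\phi$ be any semipositive metric, and $F\subset E$ a saturated subsheaf of rank $0<p<r$. There are PL metrics $h_s$, $s\in\mathbb N$, with
$$\M_\phi(h_s)=-sp\big(\mu(F)-\mu(E)\big)+O(1),\qquad\int u_{h_s}\,\omega_\phi^n\to\infty.$$
\end{prop}

\begin{proof}
Generators of $(E/F)^*\otimes L^l$ give a map $\sigma:E\to(L^l)^{\oplus q}$ with kernel $F$, of constant rank outside codimension two. Put
$$h_s=\max(e^{-s}h_0,\|\sigma\,\cdot\|_\psi).$$
On a higher model, $h_s$ is defined by a subbundle of the fixed bundle $\cE_0\oplus(\cL^l)^{\oplus q}$, namely the extension of the image of $(t^s,\sigma)$. By Remark \ref{mass} and \eqref{change}, $\M_\phi(h_s)-\M_\psi(h_s)$ is bounded.

We compute $\M_\psi$ on the curve $C$ attached to $\omega_\psi^{n-1}$, where $\sigma$ has constant rank. On a higher model of $C$, $\sigma$ has a Smith normal form locally. So for large $s$, increasing $s$ rescales a frame of $F$ by a constant and fixes the complementary vectors. Lemma \ref{geod} gives the first formula. Finally $u_{h_s}\to\infty$ wherever $\sigma\ne0$, hence almost everywhere, and Fatou's lemma applies.
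\end{proof}

\section{Uniform estimates}\label{s5}

We assume that $E$ is semistable and keep the semiample metric $\psi$. The next lemma replaces the smoothing effect of the heat flow.

\begin{lem}\label{smooth}
Let $n\ge2$ and let $S$ be a product of $n-2$ classes of semiample metrics on $L$. Let $\phi$ be ample on a schematic model $\cX$ on which $S$ and $\psi$ are defined. Put $T=\omega_\phi S$, $T'=\omega_\psi S$ and $\nu=\omega_\phi^2S$. For every PL metric $g$ there is a PL metric $h$ with
\begin{gather}
\M_T(h)+\int d(h,g)\,\nu\le\M_T(g),\label{sm1}\\
\M_{T'}(h)\le\M_T(h)+c_0\sup|\phi-\psi|.\label{sm2}
\end{gather}
The constant $c_0$ depends only on $(X,L,E,h_0)$.
\end{lem}

\begin{proof}
Take $m$ large, with $N(g)\in\cB_m$. On $\cB_m$ the left side of \eqref{sm1} has discrete values, and it is bounded below by Proposition \ref{base}. Let $N$ be a minimizer, and $h$ its parabolic metric. Lemma \ref{retract} gives \eqref{sm1}.

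Let $\nu_i$ be the mass of $\nu$ at $x_i$. We claim that
\begin{equation}\label{pos}
\frac{mb_i}{2r}\,\Delta(N_i)\cdot S\ge-2r\nu_i.
\end{equation}
If $\nu_i=0$, the effective cycle $S\cdot D_i$ vanishes because $\phi$ is ample, and both sides are zero. Suppose $\nu_i>0$. Comparing $N$ with $N^{F,1}$ by \eqref{var}, we get for all saturated $F\subset N_i$
$$\deg^0F\le\nu_i+O(1/m)\le2\nu_i.$$
Let $G_a$, of rank $r_a$, be the Harder-Narasimhan factors of $N_i$ with respect to $T$, and $\xi_a=c_1(G_a)/r_a-c_1(N_i)/r$. Then $mb_i|\xi_a\cdot T|\le2\nu_i$. By the Hodge index theorem, $mb_i\,\xi_a^2\cdot S\le4\nu_i$.

We use Bogomolov's inequality in the following form \cite[Theorem 3.2]{Lan}. In characteristic zero, let $G$ be torsion-free and semistable for nef classes $H_1,\dots,H_{n-1}$ with numerically nonzero product. Then $\Delta(G)H_2\cdots H_{n-1}\ge0$. This applies on $D_i'$, which has a finite flat cover by a smooth projective variety, because such pull-backs preserve semistability. So $\Delta(G_a)\cdot S\ge0$, and \eqref{pos} follows from
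$$\frac{\Delta(N_i)}{2r}=\sum_a\frac{\Delta(G_a)}{2r_a}-\frac12\sum_ar_a\xi_a^2 .$$

Thus $\frac1{2r}\Delta(N)S+2r\nu$ is a positive measure. Its mass and that of $\nu$ are intersection numbers on $X$. Hence the total variation of $\Delta(N)S$ is bounded in terms of $(X,L,E)$. Since $\phi-\psi$ is defined on $\cX$, the projection formula allows us to use this measure in \eqref{change}. Together with Remark \ref{mass} for $\cE_0$, this proves \eqref{sm2}.
\end{proof}

\begin{thm}\label{uniform}
Given $A>0$, there are $\delta\ge0$ and $c$ such that
$$\M_T(h)\ge\delta\int u_h\,\omega_{\phi_0}T-c$$
for all PL metrics $h$ and all semipositive $\phi_0,\dots,\phi_{n-1}$ with $|\phi_j-\psi|\le A$. If $E$ is geometrically stable, one can take $\delta>0$.
\end{thm}

\begin{proof}
For fixed $h$, both sides are continuous in the $\phi_j$, so we may assume these semiample. Below, $c$ denotes constants depending only on $A$ and the fixed data. Once $\M_T\ge-c$ is known, \eqref{CS} and \eqref{dir} show that changing $\phi_0$ changes the integral by at most $c(\M_T(h)+c)^{1/2}$. So it suffices to treat one $\phi_0$ for each $T$.

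We argue by induction on the number of indices $j\ge1$ with $\phi_j\neq\psi$. If there are none, we use Proposition \ref{base}. Otherwise write $T=\omega_\phi S$, the result being known for $T'=\omega_\psi S$. Take a schematic model on which all the metrics are defined and $L$ has an ample metric $\chi$. By continuity we may replace $\phi$ by $(1-\eps)\phi+\eps\chi$, so Lemma \ref{smooth} applies.

Let $g$ be any PL metric and $h$ the metric of that lemma. Then
$$\M_T(g)\ge\M_T(h)\ge\M_{T'}(h)-c\ge-c,$$
which settles the semistable case. In the stable case, the induction hypothesis with $\phi_0=\phi$ and \eqref{sm2} give
$$\int u_h\,\omega_\psi T=\int u_h\,\omega_\phi T'\le c(\M_T(h)+c).$$
By the first paragraph, the same bound holds for $\int u_h\,\nu$. Since $u_g\le u_h+d(h,g)$, inequality \eqref{sm1} yields $\int u_g\,\nu\le c(\M_T(g)+c)$.
\end{proof}

\section{Hermitian metrics on a degenerating family}\label{s6}

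We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. For a Hermitian metric $H$, let $A_H$ be its Chern connection and $\Theta_H=\frac{\sqrt{-1}}{2\pi}F_H$. Given a closed $(1,1)$-form $\omega\ge0$ on a compact K\"ahler orbifold of dimension $n$, and a constant $\lambda$, put
$$\err(H)=\int\big|\Theta_H\wedge\omega^{n-1}-\lambda\,\omega^n\big|_H .$$

\subsection{An \texorpdfstring{$L^1$}{L1} estimate}

\begin{prop}\label{L1}
Let $H$ and $H'=He^s$ be smooth metrics on a holomorphic bundle of rank $r$, and $\eps=\err(H)+\err(H')$. Let $s_1\ge\dots\ge s_r$ be the eigenvalues of $s$. If $u$ is $s_a$ or $s_a-s_{a+1}$, and $y<y'$, then
\begin{equation}\label{trunc}
\int_{\{y<u<y'\}}du\wedge d^cu\wedge\omega^{n-1}\le c(r)\,\eps\,(y'-y).
\end{equation}
Let $\Omega$ be a smoothly bounded domain with $\omega>0$ on $\bar\Omega$, and $m_a$ the median of $s_a$ on $\Omega$. Identify the two Hermitian bundles by $e^{s/2}$. Then
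$$\|s_a-m_a\|_{L^1(\Omega)}\le c\,\eps,\qquad\|A_{H'}-A_H\|_{L^1(\Omega)}\le c(\eps+\sqrt\eps),$$
where $c$ depends only on $r$, $n$, and the volume and Sobolev-Poincar\'e constant of $\Omega$.
\end{prop}

\begin{proof}
Let $\rho$ be the sum of the two densities defining $\eps$. The Lipschitz function $u_p=s_1+\dots+s_p$ is the uniform limit of $q^{-1}\log\tr\Lambda^pe^{qs}$. The standard inequality for such traces (cf. \cite{UY,Si}) gives
$$dd^cu_p\wedge\omega^{n-1}\ge-c\rho.$$
The left side has total mass zero, so its total variation is at most $c\eps$. The same then holds with $u$ in place of $u_p$, and testing against a truncation of $u$ gives \eqref{trunc}.

We follow the truncation method of \cite{BG}, with $u=s_a$. By \eqref{trunc} and the Sobolev inequality with an exponent $q>2$, the set $\{|u-m_a|>2^j\eps\}\cap\Omega$ has volume at most $c2^{-jq/2}$. By Cauchy-Schwarz, the integral of $|du|$ over $\{2^j\eps<|u-m_a|\le2^{j+1}\eps\}\cap\Omega$ is at most $c\eps2^{j/2-jq/4}$. Summing over $j\ge0$, and adding the set $\{|u-m_a|\le\eps\}$, we get $\|ds_a\|_{L^1(\Omega)}\le c\eps$. This implies the first estimate.

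On the open set $\{s_p>s_{p+1}\}$, let $P$ be the projection onto the first $p$ eigenvectors. It is orthogonal for both metrics, and $\partial u_p=\tr(Pe^{-s}\partial_He^s)$. Differentiating, and using a unitary eigenbasis at the point, we find
\begin{align*}
dd^cu_p&=\tr\big(P(\Theta_H-\Theta_{H'})\big)+\beta_p,\\
\beta_p&=\frac{\sqrt{-1}}{2\pi}\sum_{a,b}|e^{s_a-s_b}-1|\;\overline{(\bar\partial P)_{ab}}\wedge(\bar\partial P)_{ab}.
\end{align*}
Therefore
\begin{equation}\label{beta}
\int_{\{s_p>s_{p+1}\}}\beta_p\wedge\omega^{n-1}\le c\eps.
\end{equation}
The $(0,1)$-part of $A_{H'}-A_H$ is $-(\bar\partial e^{s/2})e^{-s/2}$. Suppose $s_a\ne s_b$, and take a gap $p$ between them. The $(a,b)$ entry then has norm $|e^{(s_a-s_b)/2}-1||(\bar\partial P)_{ab}|$. As $(e^{x/2}-1)^2\le|e^x-1|$, these entries have $L^2$ norm at most $c\sqrt\eps$.

It remains to treat the diagonal blocks. Almost everywhere on $\{s_a=s_b\}$ we have $ds_a=ds_b$. The directional derivatives of the eigenvalues are the eigenvalues of the diagonal blocks of the derivative of $s$. So almost everywhere these blocks are the scalars $ds_a$, which were estimated above.
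\end{proof}

In the next lemma, $D$ is a projective orbifold and $\omega$ is the pull-back of a K\"ahler form in the hyperplane class by a generically finite map to projective space. We fix a dense Zariski open set $U$ on which $\omega>0$ and $D$ is a trivial gerbe over a manifold, and regard $U$ as that manifold.

\begin{lem}\label{gap}
Let $G$ be a bundle on $D$, stable for $\omega^{n-1}$, of slope $\lambda\int\omega^n$. There is $\eps_0>0$ with the following property. Let $H_j$ and $H_je^{s^{(j)}}$ be metrics with $\err\le\eps_0$, on bundles over compact K\"ahler orbifolds. Suppose that these data, with the metrics $H_j$, converge smoothly on compact subsets of $U$ to $(\omega,G,H)$, where $H$ is smooth on $D$ and $\err(H)\le\eps_0$. Then, after adding scalar constants, $s^{(j)}$ is bounded in $L^1_{loc}(U)$.
\end{lem}

\begin{proof}
Otherwise, by Proposition \ref{L1}, a difference of medians $m_p-m_{p+1}=4y_j$ tends to infinity along a subsequence. Let $\chi_j$ be the function of $s_p-s_{p+1}$ that is $0$ below $y_j$, $1$ above $2y_j$, and affine in between. Then $\chi_j\to1$ in measure on $U$, and its energy tends to zero by \eqref{trunc}.

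By \eqref{beta}, $\chi_j(1-P)$ has energy at most $c\eps_0$, and $\chi_jP\bar\partial P\to0$ in $L^2$. So a weak limit is an orthogonal projection $\Pi$ on $U$, of rank $\rk G-p$ and energy at most $c\eps_0$, with $(1-\Pi)\bar\partial\Pi=0$. By \cite{UY} it defines a coherent subsheaf of $G|_U$. The generic stabilizer acts on the stable bundle $G$ by scalars, so it preserves this subsheaf.

By Crofton's formula, $\Pi$ has finite energy on almost every linear section of dimension one. On such a curve the subsheaf extends across the punctures \cite[Lemma 10.6]{Si}. A meromorphic function on $U$ that is rational on almost all these curves is rational. Hence the subsheaf extends to a saturated subsheaf $F\subset G$. The Chern-Weil formula gives $c_1(F)\cdot\omega^{n-1}\ge\lambda\rk F\int\omega^n-c\eps_0$. Degrees form a discrete set, so this contradicts stability if $\eps_0$ is small.
\end{proof}

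\subsection{Approximate solutions}\label{setup}
Let $\cX\to\DD$ be a projective family over a disc, with smooth total space and reduced simple normal crossing central fibre $\sum D_i$. Let $f:\cX\to\PP^q\times\DD$ be a morphism over $\DD$ that is an embedding over $\DD^*$. Every projective family that is smooth over $\DD^*$ is dominated by such a family after base change. Let $\omega$ be the pull-back of a closed $(1,1)$-form that is K\"ahler, in the hyperplane class, on each $\PP^q\times\{t\}$. Let $E$ be a coherent sheaf on $\cX$, locally free over $\DD^*$.

These data define $(X,L,E)$ over $\mathbb C((t))$ and a semiample metric $\phi$. A parabolic metric is determined by data of finite order along the central fibre. So, after shrinking $\DD$, it is given by a holomorphic bundle $\cE$ on an orbifold $\cY\to\cX$. A smooth Hermitian metric on $\cE$ will be called \emph{adapted} to it.

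Assume that \eqref{HE} holds on the components $D$ of $\cY$ with $\int_D\omega^n=0$. On a component of positive volume, let $G_a$ be the stable factors of a Harder-Narasimhan-Seshadri filtration of $\cE|_D$, with slopes $\lambda_a\int_D\omega^n$. On a modification $\hat D\to D$ they are vector bundles. Fix a K\"ahler form $\eta$ on $\hat D$ and put $\omega_\delta=\omega+\delta\eta$. The construction below follows the approximate critical structures of \cite{DW2}.

\begin{prop}\label{approx}
\begin{enumerate}
\item Let $D$ have positive volume. On a dense Zariski open set $U_D$, the Hermitian-Einstein connection of $(G_a,\omega_\delta)$ converges as $\delta\to0$ to a Hermitian-Einstein connection of $(G_a,\omega)$. We denote the direct sum of these limits by $A_D$.
\item Given $\eps>0$ and compact sets in the $U_D$, there is an adapted metric $H^\eps$ such that on every component
$$\int_D\big|\Theta_{H^\eps}\wedge\omega^{n-1}-\Psi_D\,\omega^n\big|\le\eps.$$
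Here $\Psi_D$ is self-adjoint with constant eigenvalues $\lambda_a$, and is zero if $D$ has volume zero. On the given compact sets, $A_{H^\eps}$ is within $\eps$ of $A_D$ after a unitary identification.
\end{enumerate}
\end{prop}

\begin{proof}
There is nothing to do on components where $\omega^{n-1}=0$. On the other components of volume zero we also take stable factors, with $\lambda_a=0$.

The degrees of subsheaves of $G_a$ are discrete for $\omega^{n-1}$, and bounded above for each $\omega^j\eta^{n-1-j}$. So $G_a$ is $\omega_\delta$-stable for small $\delta$, and has a Hermitian-Einstein metric $H_{a,\delta}$ by the orbifold Uhlenbeck-Yau theorem \cite{ES}. Its Einstein constant $\lambda_{a,\delta}$ satisfies $|\lambda_{a,\delta}-\lambda_a|\int\omega_\delta^n=O(\delta)$. Since $\int\omega_\delta^n\ge c\delta$, it is bounded. By Chern-Weil theory the curvature is bounded in $L^2(\omega_\delta)$.

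The form $\omega_\delta^{n-1}-\omega^{n-1}$ lies between $0$ and $\omega_\delta^{n-1}$ and has mass $O(\delta)$. Its $L^2(\omega_\delta)$ norm is therefore $O(\sqrt\delta)$. Hence $\err(H_{a,\delta})=O(\sqrt\delta)$ with respect to $(\omega,\lambda_a)$.

For (1), apply Lemma \ref{gap} to $H_{a,\delta_0}$ and $H_{a,\delta}$, with $\delta_0$ small and fixed. After scaling, the logarithm of their ratio is bounded in $L^1_{loc}$. It is then locally bounded by the mean value inequality, and bounded in $C^\infty_{loc}$ by the interior estimates of \cite{BS}. So subsequences converge. By Proposition \ref{L1}, two limits differ by a parallel automorphism and have the same connection.

For (2), split the filtration smoothly on $\hat D$ and take $\bigoplus c_aH_{a,\delta}$ with $c_1\ll c_2\ll\cdots$. Its connection is as close as we wish to the direct sum. This gives a metric $H^0e^s$ on $\hat D$ with the required properties, where $H^0$ is a fixed adapted metric.

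Let $\sigma$ define a divisor of $\hat D$ containing the exceptional set and the intersections with the other components. We may take $U_D$ disjoint from it. Let $\chi=\chi_0(y^{-1}\log|\sigma|^2)$, where $\chi_0$ is $0$ below $-2$ and $1$ above $-1$. The integral of $|d\chi|^2+|dd^c\chi|$ is $O(1/y)$. So the curvature of $H^0e^{\chi s}$ over $\{\chi\ne1\}$ tends to zero in $L^1$ as $y\to\infty$. The endomorphisms $\chi s$ on the various components have disjoint supports, and extend smoothly to $\cY$.
\end{proof}

As $t\to0$, the integral over $X_t$ of a continuous density on the tangent $n$-planes of $\cY$ tends to $\sum b_D\int_D$. In particular, if the parabolic metric is Hermitian-Einstein,
\begin{equation}\label{errt}
\limsup_{t\to0}\err(H^\eps|_{X_t})\le c\,\eps .
\end{equation}

\subsection{The logarithmic scale}
In this subsection $f$ is an embedding. By Lemma \ref{retract}, Proposition \ref{approx} then applies to every $N\in\cB$. Put $\ell=\log|t|^{-2}$, and let $K^0(H)$ be the trace-free part of $\Theta_H\wedge\omega^{n-1}/\omega^n$. The flow
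\begin{equation}\label{flow}
H^{-1}\partial_\tau H=-K^0(H)
\end{equation}
is Donaldson's heat flow up to a conformal factor and a constant change of time. It is the gradient flow of the geodesically convex Donaldson functional $M_t$, and it contracts the distance $d_t(H,H')=\|\log H^{-1}H'\|_{L^2(X_t,\omega^n)}$ \cite{Do,Si}. With $\Psi^0_i$ the trace-free part of $\Psi_{D_i}$, put
$$v(N)^2=\sum_i|\Psi_i^0|^2\int_{D_i}\omega^n.$$

\begin{lem}\label{scale}
Let $H,H'$ be adapted to $N,N'\in\cB$, with equal determinants. Let $H_t(\tau)$ solve \eqref{flow} on $X_t$, starting from $H$. As $t\to0$, uniformly for bounded $\tau$,
\begin{gather}
M_t(H')-M_t(H)=\ell\big(\M_\phi(N')-\M_\phi(N)\big)+O(1),\label{slope}\\
M_t(H_t(\tau\ell))\ge M_t(H)-v(N)\,d_t(H_t(\tau\ell),H)-o(\ell).\label{lower}
\end{gather}
\end{lem}

\begin{proof}
Adapted metrics have bounded $\err$. By convexity, the left side $w(t)$ of \eqref{slope} is therefore $O(\sup_{X_t}|\log H^{-1}H'|)$. So $w=O(\ell)$, and another choice of adapted metrics changes $w$ by $O(1)$. We may thus assume $H=H'$ near the boundary of the disc.

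On $\DD^*$, the Bott-Chern formula says that $dd^cw$ is the fibre integral of $\frac1{2r}(\Delta(H')-\Delta(H))\wedge\omega^{n-1}$. In normal crossing coordinates one sees that its density is $O(|t|^{\kappa-2})$ for some $\kappa>0$, so it has a bounded potential. Its total mass is the localized Chern number $\M_\phi(N')-\M_\phi(N)$. Since $w=O(\ell)$ and $w$ vanishes near the boundary, \eqref{slope} follows.

There is a relative K\"ahler form on $\cY$ that equals $c\omega+dd^c\rho$ over $\DD^*$, with $|\rho|\le c\ell$ on $X_t$. A multiple of it dominates $\pm\Theta_H$. Let $s_1$ be the top eigenvalue of $\log H^{-1}H_t(\tau)$. Then $s_1+c'\rho-c''\tau$ is a subsolution of the heat equation for suitable constants. As the determinant is fixed, $|\log H^{-1}H_t(\tau\ell)|\le c\ell$ for bounded $\tau$.

Now write $H_t(\tau\ell)=H^\eps e^s$. By convexity and Proposition \ref{approx},
\begin{align*}
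M_t(H^\eps e^s)-M_t(H^\eps)&\ge\int\tr\big(sK^0(H^\eps)\big)\omega^n\\
&\ge-v(N)\|s\|_{L^2}-(c\eps+o(1))\sup|s| .
\end{align*}
Replacing $H^\eps$ by $H$ changes each term by a quantity bounded independently of $t$. Since $\eps$ is arbitrary, \eqref{lower} follows.
\end{proof}

\section{Main results}\label{s7}

\begin{thm}\label{thm1}
Let $\phi$ be a semipositive PL metric on $L$. Then $E$ has a Hermitian-Einstein PL metric if and only if it is slope semistable. Every such metric minimizes $\M_\phi$. It can be chosen parabolic on any schematic model on which $\phi$ is defined.
\end{thm}

\begin{proof}
At a Hermitian-Einstein metric, both correction terms in Lemma \ref{geod} are nonnegative. So it minimizes $\M_\phi$, and $E$ is semistable by Proposition \ref{converse}.

Conversely, let $E$ be semistable. By Theorem \ref{uniform} and Lemma \ref{cell}, $\M_\phi$ has a minimizer $N\in\cB$. Letting $s\to0$ in \eqref{var}, we see that $\deg^0F\le0$ for all $F\subset N_i$.

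It remains to adjust the slopes. For $q$ divisible enough, $\cA=q(\det N-r\lambda\cL)$ is a line bundle whose restriction $A$ to $X$ has slope zero. The bundle $\cO\oplus A$ is semistable. Theorem \ref{uniform}, applied to its diagonal metrics, shows that
$$Z\mapsto-(2c_1(\cA)\cdot Z+Z^2)\cdot\omega_\phi^{n-1}$$
is bounded below on the vertical $\Q$-divisors of $\cX$. This rational quadratic function therefore has a rational critical point $Z$, and $(c_1(\cA)+Z)\cdot D_i\cdot\omega_\phi^{n-1}=0$ for all $i$. So $N(Z/qr)$ satisfies \eqref{HE} on each $D_i'$.

A component of a higher model that dominates $D_i'$ is generically a gerbe over it. Saturated subsheaves correspond, and the projection formula gives \eqref{HE} there. The other components have volume zero and are covered by Lemma \ref{retract}.
\end{proof}

Now let $\phi$ be any semipositive metric. Consider the families of norms that are limits, in measure for $\omega_\phi^n$, of PL metrics with determinant $\det h_0$. Let $\overline\M_\phi$ be the lower semicontinuous envelope of $\M_\phi$ on this space. A minimizer of $\overline\M_\phi$ with finite value is a \emph{weak solution} of the trace-free Hermitian-Einstein equation. We call $\M_\phi$ \emph{coercive} if $\M_\phi(h)\ge\delta\int u_h\,\omega_\phi^n-c$ for some $\delta>0$.

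\begin{thm}\label{thm2}
Let $\phi$ be a continuous semipositive metric on $L$.
\begin{enumerate}
\item $E$ is semistable if and only if $\M_\phi$ is bounded below.
\item $E$ is geometrically stable if and only if $\M_\phi$ is coercive over every finite extension of $K$. In that case there is a weak solution $h$, and $\int u_h\,\omega_\phi^n<\infty$.
\end{enumerate}
The constants are uniform when $\phi$ ranges over a set that is bounded for the uniform norm.
\end{thm}

\begin{proof}
The equivalences and the uniformity follow from Theorem \ref{uniform} and Proposition \ref{converse}.

For existence, recall that the norms with fixed determinant form a complete CAT(0) space for $d_2=(\sum f_a^2)^{1/2}$ \cite{BE}. Its geodesics are those of Lemma \ref{geod}. Let $\Sigma_j$ be the set of PL metrics with determinant $\det h_0$ and $\M_\phi\le\inf\M_\phi+1/j$. It is stable under midpoints. By coercivity,
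$$J(h)=\int\sqrt{1+d_2(h,h_0)^2}\;\omega_\phi^n$$
is bounded on $\Sigma_1$, so $\inf_{\Sigma_j}J$ increases to a finite limit. Choose $g_j\in\Sigma_j$ with $J(g_j)\le\inf_{\Sigma_j}J+1/j$. If $g_{jl}$ is the midpoint of $g_j$ and $g_l$, then $J(g_j)+J(g_l)-2J(g_{jl})\to0$ as $j,l\to\infty$.

By comparison with the Euclidean plane, the integrand of this difference is nonnegative. It is at least $c(y)\,d_2(g_j,g_l)^2$, with $c(y)>0$, where both norms are within $y$ of $h_0$. The remaining set has measure $O(1/y)$. So $(g_j)$ is Cauchy in measure. Its limit is a weak solution, and is integrable by Fatou's lemma.
\end{proof}

We return to the complex families of Section \ref{setup}. A relatively compact domain in the smooth part of the central fibre is identified with a domain of $X_t$, by diffeomorphisms tending to the identity.

\begin{thm}\label{thm3}
Suppose that $E_t$ is stable for $t\ne0$, with Hermitian-Einstein metric $H_t$. More generally, let $E_t$ be semistable and $H_t$ any metrics with $\err(H_t)\to0$. Let $N$ be a parabolic metric given by Theorem \ref{thm1}.
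\begin{enumerate}
\item Let $D=D_i$ have positive volume. As $t\to0$, the connections $A_{H_t}$ converge modulo gauge in $L^1_{loc}(U_D)$ to $A_D$, the direct sum of the Hermitian-Einstein connections on the stable factors of the reduction $N_i$.
\item If the $H_t$ are Hermitian-Einstein, every sequence $t_j\to0$ has a subsequence along which this convergence is smooth outside a closed set of real codimension at least four.
\item Suppose moreover that $f$ is an embedding and that one $N_i$ is stable. After multiplying the $H_t$ by constants, for every $j$ and every nonzero meromorphic section $\sigma$ of $E$,
$$\frac{\log|\sigma|_{H_t}}{\log|t|^{-1}}\longrightarrow\log\|\sigma\|_N(x_j)$$
locally uniformly on a dense Zariski open subset of $D_j$.
\end{enumerate}
\end{thm}

\begin{proof}
Semistability is open, so $E$ is semistable over $\mathbb C((t))$ and $N$ exists. Fix $\Omega\Subset U_D$, and apply Proposition \ref{L1} on $X_t$ to $H^\eps$ and $H_t=H^\eps e^s$. Its constant is uniform in $t$, because it involves only the geometry of $\Omega$. By \eqref{errt} and Proposition \ref{approx}, after unitary identifications,
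$$\limsup_{t\to0}\|A_{H_t}-A_D\|_{L^1(\Omega)}\le c\sqrt\eps .$$
This proves (1).

In (2), the curvatures are bounded in $L^2$ by Chern-Weil theory. So a subsequence converges smoothly modulo gauge outside such a set \cite{Ti}. The unitary maps comparing these gauges with those of (1) are bounded in $W^{1,1}_{loc}$, and subconverge almost everywhere. Their limit is parallel, so it is a smooth isomorphism between the two limits.

For (3), take $\eps$ small. By Lemma \ref{gap}, we can scale $H_t$ so that $s$ is bounded in $L^1_{loc}$ near the stable component. This normalization works for all small $\eps$ at once.

Near a general point of $D_j\cap D_l$, the fibre $X_t$ is the product of a ball and the annulus $\{z_0z_1=t\}$, whose modulus is comparable to $\ell$. Let $y$ be the absolute difference between the medians of $s_a$ on fixed collars at the two ends. Truncate $s_a$ at these medians. By Proposition \ref{L1}, the means of the truncation on the collars differ by at least $y-c$. So its energy along the annuli is at least $c^{-1}(y-c)_+^2/\ell$. By \eqref{trunc} it is at most $c\eps y$. Thus $y\le c\eps\ell+c$.

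The central fibre is connected, so $\limsup\ell^{-1}\|s\|_{L^1}\le c\eps$ on compact subsets of each $U_{D_j}$. The mean value inequality gives the same bound in $L^\infty$. The stated limit holds for every adapted metric, by the definition of $\|\sigma\|_N(x_j)$. Letting $\eps\to0$ concludes the proof.
\end{proof}

Finally, let $f$ be an embedding and let $E$ be arbitrary. Fix $N\in\cB$. Let $\cB_{\mathbb R}$ be the product over $i$ of the Bruhat-Tits buildings of norms at $x_i$ having the determinant of $N$. It is a complete CAT(0) space for
$$\dist^2=\sum_id_2(x_i)^2\int_{D_i}\omega^n.$$
By Lemma \ref{cell}, $\M_\phi$ extends to $\cB_{\mathbb R}$ as a polynomial on each cell.

\begin{thm}\label{thm4}
The function $\M_\phi$ is convex and lower semicontinuous on $\cB_{\mathbb R}$. Let $N(\tau)$ be its gradient flow starting from $N$. Let $H_t(\tau)$ solve \eqref{flow} on $X_t$, starting from a metric adapted to $N$. Then for all $\tau\ge0$, all $i$ and every nonzero meromorphic section $\sigma$ of $E$,
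$$\frac{\log|\sigma|_{H_t(\tau\log|t|^{-2})}}{\log|t|^{-1}}\longrightarrow\log\|\sigma\|_{N(\tau)}(x_i)$$
in $L^2_{loc}$ on a dense Zariski open subset of $D_i$.
\end{thm}

\begin{proof}
Convexity follows from Lemmas \ref{geod} and \ref{retract}, by approximation inside an apartment.

At a rational point, the descending slope of $\M_\phi$ equals $v$. Indeed, by the maximality of the Harder-Narasimhan polygons, the linear term of Lemma \ref{geod} is at least $-v$ times the distance. Equality is obtained by moving the weights with velocity $\Psi_i^0$ along the Harder-Narasimhan filtrations. Two points of an open face lie in the same cells, and the Hessians on cells are uniformly bounded. So the slope, which we denote by $v$ everywhere, is finite and continuous on each open face. A convex function with finite slope is lower semicontinuous. Its gradient flow exists \cite{Ma}, and from any starting point $N$ it satisfies
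\begin{equation}\label{naflow}
\begin{gathered}
\dist(N(s),N)\le s\,v(N),\\
\M_\phi(N(s))=\M_\phi(N)-s\,v(N)^2+o(s).
\end{gathered}
\end{equation}

Consider the families $(H_t)$ of metrics with the given determinant, with the pseudo-distance $\limsup_{t\to0}\ell^{-1}d_t$, and take the separated completion. Running \eqref{flow} for time $s\ell$ defines a semigroup of contractions $\Phi_s$ of this space. For two adapted metrics, the eigenvalues of $\ell^{-1}\log H^{-1}H'$ are bounded and tend to $-f_a(x_i)$ near a general point of $D_i$. So adapted metrics define an isometric embedding $\iota$ of the rational points of $\cB_{\mathbb R}$, and then of all of $\cB_{\mathbb R}$.

Let $H,H'$ be adapted to rational points $N,N'$. By convexity of $M_t$ and Lemma \ref{scale},
\begin{align*}
\frac12\frac d{ds}\frac{d_t(H_t(s\ell),H')^2}{\ell^2}&\le\frac{M_t(H')-M_t(H_t(s\ell))}\ell\\
&\le\M_\phi(N')-\M_\phi(N)+v(N)\frac{d_t(H_t(s\ell),H)}\ell+o(1).
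\end{align*}
Taking $H'=H$ gives $\ell^{-1}d_t(H_t(s\ell),H)\le s\,v(N)+o(1)$. Inserting this bound and integrating, we obtain
\begin{equation}\label{EVI}
\begin{split}
\dist(\Phi_s\iota N,\iota N')^2\le{}&\dist(N,N')^2+s^2v(N)^2\\
&+2s\big(\M_\phi(N')-\M_\phi(N)\big).
\end{split}
\end{equation}
Approximating within open faces extends \eqref{EVI} to all $N,N'\in\cB_{\mathbb R}$.

For $N'=N(s)$, the right side of \eqref{EVI} is $o(s^2)$ by \eqref{naflow}. Apply this with $N(\tau)$ as starting point. As $\Phi_s$ is a contraction, the Lipschitz function $y(\tau)=\dist(\Phi_\tau\iota N,\iota N(\tau))$ satisfies $y(\tau+s)\le y(\tau)+o(s)$ for every $\tau$. Since $y(0)=0$, it vanishes identically. The difference of $\log|\sigma|$ for two metrics is bounded by their pointwise distance, so the stated convergence follows by approximating $N(\tau)$ by rational points.
\end{proof}

In particular, when $E$ is semistable, $\M_\phi(N(\tau))$ decreases to the minimum attained in Theorem \ref{thm1}. At the logarithmic scale, Donaldson's heat flow is thus a continuous form of Langton's algorithm: it modifies the model along the Harder-Narasimhan filtrations of its reductions, at speeds given by their slopes.

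\end{document}
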